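# Belief propagation from a small random start: optimal recovery in the sparse block model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decelle, Krzakala, Moore and Zdeborová conjectured that ordinary belief propagation (BP), started from random messages, recovers the communities of the sparse stochastic block model with optimal accuracy. We prove this for two communities and polynomially small random initial messages, whenever the mean degree is at least 40, all the way down to the Kesten–Stigum threshold. We also prove it at every degree when the signal-to-noise ratio is at least 5. For all parameters above the threshold, we show that BP leaves the uninformative fixed point along a deterministic profile with an explicit random time shift.

## 1. Introduction

### The problem

Fix $d>1$ and $0<|\theta|<1$. Put $\lambda=d\theta$ and $\kappa=d\theta^2$. Give $n$ vertices independent uniform labels $\sigma_v=\pm1$, and join each pair $u,v$ independently with probability $d(1+\theta\sigma_u\sigma_v)/n$. The *overlap* of an estimate $\hat\sigma\in\{\pm1\}^n$ is $|n^{-1}\sum_v\sigma_v\hat\sigma_v|$. Positive overlap is possible exactly when $\kappa>1$ [10, 11, 13]. We assume $\kappa>1$ throughout.

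Let $f(x)=\operatorname{artanh}(\theta\tanh x)$. The BP algorithm of [6], with parallel updates and in half log-likelihood coordinates, is
$$
x_v^{t+1}=\sum_{u\sim v}f(x^t_{u\to v})-h^t,\qquad 
x^{t+1}_{v\to w}=x_v^{t+1}-f(x^t_{w\to v}),\qquad 
h^{t+1}=\frac\lambda n\sum_v\tanh x_v^{t+1}. \tag{1}
$$
The field $h$ accounts for the non-edges. We start from
$$
h^0=0,\qquad x^0_{u\to v}=n^{-\alpha}g_{u\to v},\qquad \alpha>\tfrac12\text{ fixed}. \tag{2}
$$
The $g_{u\to v}$ are i.i.d. with a fixed centred sub-Gaussian law of variance one, independent of the graph and the labels.

The conjecture of [6] is that BP from a random start attains the optimal overlap. Mossel, Neeman and Sly [12, §1.2] record it and write that they "do not know of any approach to analyze the vanilla version of BP for this problem."

### Previous results

For a law $\mu$, let $Q\mu$ be the law of $\sum_{i=1}^{M}J_if(X_i)$. Here $M\sim\mathrm{Poisson}(d)$, $X_i\sim\mu$, and $J_i=\pm1$ has mean $\theta$, all independent. The map $Q$ is weakly continuous, commutes with reflection, and depends on $\theta$ only through $|\theta|$.

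Call $\mu$ *calibrated* if $\mu(dx)=e^{2x}\mu(-dx)$. This is the Nishimori symmetry. It says that $\mu$ is the law of the true half log-likelihood ratio of a symmetric binary-input channel. Set
$$
\mu^*=\lim_{j\to\infty}Q^j\delta_{+\infty},\qquad \mathrm{OPT}=\int|\tanh x|\,d\mu^*=\mu^*(x>0)-\mu^*(x<0).
$$
We use two known theorems.

* **(MNS)** [12, Theorem 2.8]. For each $\varepsilon>0$, the probability that an estimator has overlap above $\mathrm{OPT}+\varepsilon$ tends to zero, uniformly over estimators.
* **(YP)** [15, Theorem 1]. $Q^j\mu\to\mu^*$ for every calibrated $\mu\ne\delta_0$.

Overlap OPT is attained by the algorithm of [12], which combines graph splitting, a separate recovery algorithm and local runs of BP. This was shown in [12] for large $\kappa$ and in [15] for all $\kappa>1$.

The closest result is due to Hopkins, Hua, Mohanty, Rajaraman and Steurer [7]. They compute the second nonbacktracking eigenvector, round it randomly to signs, rescale, and run BP for a bounded number of steps. This gives overlap $\mathrm{OPT}-\varepsilon$ for every $\kappa>1$. Both approaches give BP an informative input, prepared so that (YP) applies.

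Linearised versions of BP achieve positive overlap down to the threshold [2, 4], as predicted in [8]. Nonlinear message passing from a random start has been analysed in other models, including regular planted colourings [5] and dense $\mathbb Z_2$ synchronisation [9]. To my knowledge, no optimality result for (1) from an uninformative start was known for any parameters.

### New results

Put $T_n=(\alpha+\frac12)\log_\kappa n$, and define
$$
H(s)=\lim_{j\to\infty}Q^j\delta_{s\kappa^{-j}},\qquad s\in\mathbb R. \tag{3}
$$

**Theorem 1 (all $\kappa>1$).** The limit (3) exists. There are random variables $\zeta_n\Rightarrow\mathcal N(0,1/(\kappa-1))$ such that, for integers $t_n=T_n+O(1)$ and bounded Lipschitz $\varphi$,
$$
\frac1n\sum_v\varphi(\sigma_vx_v^{t_n})-\int\varphi\,dH(\zeta_n\kappa^{t_n-T_n})\longrightarrow0\quad\text{in probability.}
$$

**Theorem 2 (optimality).** Suppose that $\kappa>1$ and
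$$
\theta^2\le\tfrac18\qquad\text{or}\qquad\kappa\ge5. \tag{4}
$$
This holds automatically if $d\ge40$. Let $t_n-T_n\to\infty$ with $t_n-T_n=o(\log n)$. Then the empirical law of $\operatorname{sign}(\zeta_n)\,\sigma_vx_v^{t_n}$ converges weakly to $\mu^*$ in probability. The overlap of $\hat\sigma_v=\operatorname{sign}(x_v^{t_n})$, with $\operatorname{sign}0=1$, converges to $\mathrm{OPT}$ in probability.

**What is not proved.** Optimality remains open when both $\theta^2>1/8$ and $\kappa<5$. Initial messages of order one, sequential updates, and times beyond $T_n+o(\log n)$ are not treated.

### Method

We follow the scheme of Baker, Chigansky, Hamza and Klebaner [3] for a small perturbation of an unstable fixed point. The system is first compared with its linearisation, which produces a random amplitude. It is then continued by the deterministic dynamics. The two stages are joined by a scaled-flow limit, of which (3) is the analogue on probability laws. Sections 2 and 4 carry this out.

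The laws $H(s)$ for small $s$ are not calibrated, so (YP) does not apply to them. Section 3 shows that BP restores calibration by itself.

## 2. The profile

In Sections 2 and 3 we take $\theta>0$ without loss of generality.

Let $\mathbb T$ be the Poisson($d$) Galton–Watson tree with a uniform label at the root $o$, in which each child copies its parent's label with probability $(1+\theta)/2$. Its Kesten–Stigum martingale is
$$W_j=\lambda^{-j}\sigma_o\sum_{|u|=j}\sigma_u.$$
We have $EW_j=1$ and $E(W_{j+1}-W_j)^2=\kappa^{-j-1}$. So $W_j\to W$ in $L^2$, and $EW^2=\kappa/(\kappa-1)$.

For $p\ge2$, the $p$th cumulant of $W_{j+1}$ has modulus at most $d\lambda^{-p}|EW_j^p|$, and $d\lambda^{-p}<1$. By induction on $p$, all moments of $W$ are finite. Write $[X]$ for the law of $X$.

**Lemma 3.** The limit (3) exists in the Wasserstein distance $\mathcal W_2$ and is continuous in $s$. It satisfies $H(\kappa s)=QH(s)$, and $\mathcal W_2(H(s),[sW])=O(s^2)$ as $s\to0$. Moreover, $Q^j[s\kappa^{-j}W_i]\to H(s)$ as $i,j\to\infty$, uniformly for bounded $s$.

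*Proof.* Put $b=1-\kappa^{-1/2}$ and
$$D(\mu,\nu)=\max\big(|\operatorname{mean}\mu-\operatorname{mean}\nu|,\ b\,\mathcal W_2(\mu,\nu)\big),\qquad |\mu|=D(\mu,\delta_0).$$
Couple $X\sim\mu$ and $\tilde X\sim\nu$ optimally, and let $\Delta=X-\tilde X$. We have $0\le1-f'(x)/\theta\le\tanh^2x\le|x|$. So the difference $\Delta'$ after one coupled step satisfies
$$
|E\Delta'|\le\kappa|E\Delta|+\kappa\|\Delta\|_2(\|X\|_2+\|\tilde X\|_2),\qquad \operatorname{Var}\Delta'\le\kappa\|\Delta\|_2^2 .
$$
Since $b+\kappa^{-1/2}=1$, it follows that
$$D(Q\mu,Q\nu)\le\kappa\big(1+b^{-2}(|\mu|+|\nu|)\big)D(\mu,\nu).$$
Iterate this, first with $\nu=\delta_0$ to control $|Q^i\mu|$. We get
$$
D(Q^j\mu,Q^j\nu)\le C_S\kappa^jD(\mu,\nu)\quad\text{whenever }|\mu|,|\nu|\le S\kappa^{-j}. \tag{5}
$$
For small $S$ the correction factors have a bounded product. A larger $S$ costs only a bounded number of extra steps.

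Since $|f(x)-\theta x|\le x^2$ and $W\in L^4$, we have $D(Q[uW],[\kappa uW])=O(u^2)$. By (5), consecutive terms of $Q^j[s\kappa^{-j}W]$ are at distance $O(s^2\kappa^{-j})$ for bounded $s$. Their limit has all the listed properties, by (5) again.

Finally, fix $i$. Dominated convergence on the depth-$i$ tree gives $D(Q^i\delta_u,[\kappa^iuW_i])=o(u)$ as $u\to0$. Apply (5) and let $i\to\infty$. This identifies the limit with (3). ∎

## 3. BP restores calibration

Call $\mu$ *attracted* if $Q^j\nu\to\mu^*$ uniformly over $\nu$ in some weak neighbourhood of $\mu$. By continuity, if $Q\mu$ is attracted then so is $\mu$.

**Proposition 4.** Under (4), $H(s)$ is attracted for all sufficiently small $s>0$.

### 3.1 Measuring miscalibration

Put $\tau=\theta^2$ and $\beta=\sqrt{1-\tau}$. For $X\sim\mu$ and $m=\tanh X$, define
$$
a=\kappa Em,\qquad v_j=\kappa\tau^{(j-1)/2}E[(1-m)m^{2j-1}]\quad(j\ge1),\qquad N=\|v\|_{\ell^2}.
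$$
Both $a$ and $N$ are bounded, weakly continuous functions of $\mu$. We have $N=0$ exactly when the measure $(1-m)\mu$ is even, that is, when $\mu$ is calibrated.

**Lemma 5.** Suppose that, uniformly over $\nu$ in a set $\mathcal U$, we have $N(Q^j\nu)\to0$ and $a(Q^j\nu)\ge c>0$ for large $j$. Then $Q^j\nu\to\mu^*$ uniformly on $\mathcal U$.

*Proof.* The range of $Q$ is tight because $f$ is bounded. Let $\mathcal K$ be the set of limits of sequences $Q^{j_i}\nu_i$ with $j_i\to\infty$ and $\nu_i\in\mathcal U$. By tightness and continuity, $\mathcal K\subset Q^j\mathcal K$ for every $j$.

Each $\mu\in\mathcal K$ is calibrated and has $E|m|\ge c/\kappa$. In the degradation order, its channel therefore lies between the binary symmetric channel of correlation $c/\kappa$ and the perfect channel. On calibrated laws, $Q$ preserves this order, and the moments $Em^{2i}$ are monotone in it [14, Ch. 4]. These moments determine a calibrated law. Applying (YP) to the two extreme channels gives $\mathcal K=\{\mu^*\}$. ∎

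For a function of $k\in\mathbb R$, write $\langle\cdot\rangle$ for its average under $\pi(dk)=\frac12\operatorname{sech}(\pi k/2)\,dk$, and $\|\cdot\|$ for its $L^2(\pi)$ norm. Then
$$\langle e^{ikx}\rangle=\operatorname{sech}x,\qquad\langle k^2\rangle=1,\qquad\langle k^4\rangle=5.$$
As an $L^2(\pi)$-valued function, $\cosh x\sin kx$ is odd and analytic in $\tanh x$ on the unit disc. Write
$$
\cosh x\,\sin kx=\sum_{j\ge1}(\tanh x)^{2j-1}p_j(k),\qquad p_1(k)=k. \tag{6}
$$
The inner product of the left sides at $x$ and $y$ is $z/(1-z^2)$, where $z=\tanh x\tanh y$. Hence the $p_j$ are orthonormal. (Up to sign they are the odd Meixner–Pollaczek polynomials.) Define $V:\ell^2\to L^2(\pi)$ by $Vv=\sum_j\tau^{(j-1)/2}v_jp_j$.

Primes will denote quantities for $Q\mu$. With $f=f(X)$, the compound Poisson formula gives
$$
Ee^{(-1+ik)X'}=\exp\big(-\Gamma-R(k)+iI(k)\big), \tag{7}
$$
where
$$
\begin{aligned}
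\Gamma&=d\,E[1-(1-\tau m)\cosh f],\\
R(k)&=d\,E[(1-\tau m)\cosh f\,(1-\cos kf)],\\
I(k)&=d\theta\,E[(1-m)\cosh f\,\sin kf]=(Vv)(k).
\end{aligned}
$$
The last equality uses (6) and $\tanh f=\theta m$. Put
$$r=\langle R\rangle,\qquad q=\langle e^{-R}\rangle,\qquad \rho=\tau+(1-\tau)\langle k^2e^{-R}\rangle,\qquad \Phi=e^{-R}\,\frac{\sin I}{I}.$$

**Lemma 6.**

(a) $a=\Gamma+r$ and $0\le R(k)\le rk^2/\beta$.

(b) $a'\ge\kappa(1-e^{-\Gamma}q)$.

(c) $v'=\kappa e^{-\Gamma}V^*(\Phi I)$ and $N'\le\kappa e^{-\Gamma}\rho N$.

(d) $\Gamma\ge a/2-N/(2\beta)$. If $v_1\ge0$, then $\Gamma\ge a/2-\sqrt\tau N/(2\beta)$.

*Proof.* (a) We have $r=dE[(1-\tau m)(\cosh f-1)]$, which gives the identity. For the bound, use $1-\cos kf\le k^2(\cosh f-1)$ and $\cosh f\le1/\beta$.

(b) Since $1-\tanh x=e^{-x}\operatorname{sech}x$, formula (7) gives $1-Em'=\langle e^{-\Gamma-R}\cos I\rangle$.

(c) By (6), the coefficient of $p_j$ in $E[e^{-X'}\sin kX']$ is $E[(1-m')m'^{\,2j-1}]$. This and (7) give the formula for $v'$. Since $|\Phi|\le e^{-R}$, in operator norm
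$$\|V^*\Phi V\|\le\|V^*e^{-R}V\|=\|e^{-R/2}VV^*e^{-R/2}\|.$$
The last norm is at most $\rho$, because $VV^*\le\tau\,\mathrm{Id}+(1-\tau)\,p_1\otimes p_1$.

(d) Write $1-\tau m=(1-\tau m^2)-\tau m(1-m)$. Then
$$
\Gamma=dE\big[1-\sqrt{1-\tau m^2}\big]+\kappa E\big[(1-m)m(1-\tau m^2)^{-1/2}\big].
$$
The first term is at least $\kappa Em^2/2=(a-v_1)/2$. The nonconstant Taylor coefficients of $(1-z)^{-1/2}$ lie in $[0,\frac12]$. Therefore
$$\Gamma\ge\frac{a+v_1}2-\frac12\sum_{j\ge2}\tau^{(j-1)/2}|v_j|.$$
Both claims follow by Cauchy–Schwarz. ∎

### 3.2 Proof of Proposition 4 when $\tau\le1/8$

Consider the two sets of laws
$$
\mathcal R_1=\{a>0,\ v_1\ge0,\ N\le a\},\qquad\mathcal R_2=\{a>0,\ N\le0.58a\}.
$$
By Lemma 6(d), $\Gamma\ge0.311a$ on $\mathcal R_1$ and $\Gamma\ge0.189a$ on $\mathcal R_2$. On both sets, $r\le0.811a\le\beta^3a$. Lemma 6(a) also gives $\langle R^2\rangle\le5r^2/\beta^2\le6r^2$.

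**Step 1: the ratio $N/a$ contracts on $\mathcal R_1\cup\mathcal R_2$.** By Lemma 6(a),
$$
(1-\rho)a=\beta^2a\langle k^2(1-e^{-R})\rangle\ge\langle R(1-e^{-R})\rangle\ge\langle R-1+e^{-R}\rangle=r-1+q .
$$
Thus $\rho a\le\Gamma+1-q$. By Lemma 6(b), and since $0<a'/\kappa\le1$,
$$e^{-\Gamma}\rho a\le\frac{a'}\kappa-\big(1-(1+\Gamma)e^{-\Gamma}\big)\le\frac{a'}\kappa(1+\Gamma)e^{-\Gamma}.$$
Lemma 6(c) now gives
$$
\frac{N'}{a'}\le(1+\Gamma)e^{-\Gamma}\,\frac Na. \tag{8}
$$

**Step 2: $Q$ preserves $\mathcal R_1\cup\mathcal R_2$.** By (8), the only case to check is $\mu\in\mathcal R_1$ with $v_1'<0$. We show that then $Q\mu\in\mathcal R_2$.

Write $I=v_1k+I_\perp$ with $I_\perp$ orthogonal to $k$. Then $v_1^2+8\|I_\perp\|^2\le N^2$. Put $y=\Phi I$ and $w=-\langle ky\rangle>0$. Since $-0.22\le\Phi\le1$,
$$
\|y-0.39I\|\le0.61\|I\|. \tag{9}
$$
Taking the component along $k$ gives
$$w\le0.61\sqrt{N^2/8+7v_1^2/8}-0.39v_1.$$
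The right side is convex in $v_1\in[0,N]$. Checking the two endpoints gives $w\le0.22N$.

Next, square (9) and use $\langle yI\rangle\le\|y\|\|I_\perp\|$:
$$
\|y\|^2\le0.78\|y\|\|I_\perp\|+0.22\|I\|^2\le0.1\|y\|^2+0.22v_1^2+1.741\|I_\perp\|^2 .
$$
Hence $0.9\|y\|^2\le0.22N^2$, so $\|y\|^2\le N^2/4$. By Lemma 6(c) and Bessel's inequality,
$$
N'\le\kappa e^{-\Gamma}\big(\tfrac78w^2+\tfrac18\|y\|^2\big)^{1/2}\le0.272\,\kappa e^{-\Gamma}a.
$$

To bound $a'$ from below, note that $1-q\ge\langle R/(1+R)\rangle\ge r/(1+6r)$ by Cauchy–Schwarz. On $\mathcal R_1$ we have $\Gamma\ge0.45r$, so
$$
e^\Gamma-q\ge\Gamma+r\Big(\frac r{10}+\frac1{1+6r}\Big)\ge\Gamma+0.24r\ge0.47a .
$$
The middle step uses $r/10+1/(1+6r)\ge2/\sqrt{60}-1/60$. By Lemma 6(b), $a'\ge0.47\kappa e^{-\Gamma}a$. Therefore $N'\le0.58a'$.

**Step 3: conclusion.** On $\mathcal R_1\cup\mathcal R_2$, Lemma 6(b) gives both
$$a'\ge\kappa(a-3a^2)\qquad\text{and}\qquad a'\ge1-e^{-0.189a}.$$
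The first uses $\langle(\Gamma+R)^2\rangle\le6a^2$. Since $\kappa>1$, along any orbit $a$ stays above a positive constant that depends only on a lower bound for its initial value. The same is then true of $\Gamma$. By (8), $N\to0$ geometrically.

So Lemma 5 applies to each open set $\{a>c,\ v_1>0,\ N<a\}$ with $c>0$. By Lemma 3, under $H(s)$ as $s\downarrow0$,
$$Em\sim s,\qquad Em^2\sim s^2EW^2,\qquad E|m|^3=o(s^2).$$
For small $s$ this gives $v_1>0$ and $N\le a-\kappa Em^2+O(E|m|^3)<a$. Thus $H(s)$ lies in one of these open sets. ∎

### 3.3 Proof of Proposition 4 when $\kappa\ge5$

Here we use only $N'\le\kappa e^{-\Gamma}N$. The same Bhattacharyya factor appears, for calibrated laws, in [1]. Write $\Gamma=d(1-E\Lambda(X))$, where
$$
\Lambda(x)=\frac{1-\tau\tanh x}{\sqrt{1-\tau\tanh^2x}}.
$$
With $P(x)=1+\beta^2\sinh^2x$, direct computation gives
$$\Lambda^2=\beta^2+\tau e^{-2x}/P,\qquad \frac{d\Lambda}{dx}=-\tau e^{-x}P^{-3/2}.$$
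We need two pointwise bounds:
$$
\Lambda(x)\le\beta+\sqrt2(1-\beta)e^{-x},\qquad \frac{1-\Lambda(x)}\tau\ge1-e^{-x}-\frac{x^2}4. \tag{10}
$$

After squaring, the first bound reads $e^{-x}[1+\beta-2(1-\beta)P]\le2\sqrt2\beta P$. The bracket is at most $3\beta-1$, so we may assume $\beta>1/3$. With $z=-\beta\sinh x$,
$$
\beta e^{-x}=z+\sqrt{\beta^2+z^2}\le z+\tfrac12(1+\beta^2+z^2)\le(1+\beta^2/3)P.
$$
The last step is a quadratic inequality in $z$ with negative discriminant. The claim follows from
$$(3\beta-1)(1+\beta^2/3)=\tfrac83\beta^2-(1-\beta)^3\le2\sqrt2\beta^2.$$

For the second bound, use $(1-\Lambda(x))/\tau=\int_0^xe^{-y}P(y)^{-3/2}dy$. The case $x\le0$ follows from $P\ge1$. For $y>0$ we have $e^{-y}\tanh y\le1/3$, so
$$e^{-y}(1-P^{-3/2})\le\tfrac32e^{-y}\tanh^2y\le y/2.$$
Integrating proves the case $x>0$.

**Step 1: every law with $\Gamma>0.7$ is attracted.** By (7), (10) and $d(1-\beta)\ge\kappa/2$, whenever $\Gamma\ge0.7$ we have
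$$\Gamma'\ge\Psi(\Gamma),\qquad\Psi(y):=\tfrac\kappa2(1-\sqrt2e^{-y}).$$
The function $\Psi$ is increasing and concave. For $\kappa\ge5$ it satisfies $\Psi(y)>y$ at $y=0.7$ and at $y=\log\kappa$. So, after a bounded number of steps, $\Gamma$ stays above a constant larger than $\log\kappa$. Then $N\to0$ geometrically, while $a'\ge\kappa(1-e^{-0.7})$. Lemma 5 applies to the open set $\{\Gamma>0.7\}$.

**Step 2: the profile enters this set.** We claim that, for $0<s\le1$ and $X\sim Q^j\delta_{s\kappa^{-j}}$,
$$
EX\le s+\frac{0.14s^2}{\kappa-1},\qquad\operatorname{Var}X\le\frac{1.4s^2}\kappa,\qquad-\log Ee^{-X}\ge s-\frac{0.85s^2}{\kappa-1}. \tag{11}
$$
This is clear for $j=0$. Suppose it holds for $X$. By Jensen's inequality $EX\ge0$. Hence $EX^2\le1.4s^2$, and the negative part satisfies $EX_-^2\le\operatorname{Var}X$.

Using $f(x)/\theta\le x+x_-^2/2$ and (10), we obtain
$$EX'\le\kappa(EX+0.14s^2),\qquad\operatorname{Var}X'\le1.4\kappa s^2,\qquad-\log Ee^{-X'}=\Gamma\ge\kappa\psi(s),$$
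where
$$
\psi(s):=1-\exp\Big(-s+\frac{0.85s^2}{\kappa-1}\Big)-0.35s^2\ \ge\ s-\frac{0.85\kappa s^2}{\kappa-1}.
$$
These bounds imply (11) for $X'$ with $\kappa s$ in place of $s$. This completes the induction.

Letting $j\to\infty$ gives $\Gamma(H(s))\ge\kappa\psi(s)$ for $0<s\le1$. The function $\psi$ is concave, with $\kappa\psi(1/\kappa)>0.78$ and $\kappa\psi(1)>0.97$. So $H(s)$ is attracted for $s\in[1/\kappa,1]$. Since $QH(s)=H(\kappa s)$, it is attracted for all $s\in(0,1]$. ∎

## 4. BP on the graph

Now $\theta$ may have either sign, and the auxiliary notation of Section 3 is no longer in use. All estimates hold with probability tending to one. Constants $C$ depend only on $d,\theta$. The symbols $\lesssim$ and $\tilde O$ hide a power of $\log n$ that may depend on all fixed parameters.

For vectors indexed by directed edges, put $\langle x,y\rangle=n^{-1}\sum_ex_ey_e$, with norm $\|x\|$. A *state* is $z=(x,h)$, with $\|z\|^2=\|x\|^2+h^2$. Define
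$$
(Bx)_{v\to w}=\sum_{u\sim v,\,u\ne w}x_{u\to v},\qquad\check x_{u\to v}=x_{v\to u},\qquad\chi_{u\to v}=\sigma_u,
$$
$$u_k=d^{-k}B^k\mathbf 1,\qquad w_k=\lambda^{-k}B^k\chi .$$
Note that $\langle\check y,Bx\rangle=\langle\check x,By\rangle$. Write (1) as $z^{t+1}=F(z^t)$. Its linearisation at zero is
$$
L(x,h)=\big(\theta Bx-h\mathbf 1,\ \lambda(\theta\langle\mathbf 1,x\rangle-h)\big).
$$

### 4.1 Inputs

We use three facts from Bordenave, Lelarge and Massoulié [4]. They hold for a sufficiently small $c_0=c_0(d,\theta)>0$.

* **(G1)** For $k\le c_0\log n$, the number of nonbacktracking walks of length $k$ from any vertex is $\lesssim d^k$. This follows from their neighbourhood-growth and tangle-freeness lemmas.
* **(G2)** [4, Proposition 36]. If $\phi$ is a function of the labelled ball of radius at most $c_0\log n$ and $|\phi|\le1$, then $E|n^{-1}\sum_v\phi(v)-E\phi(\mathbb T)|\le n^{-1/5}$.
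* **(G3)** [4, Proposition 20]. If $\ell=\lfloor c\log n\rfloor$ with $0<c\le c_0$ fixed, then $\|B^\ell x\|\lesssim d^{\ell/2}\|x\|$ for all $x$ orthogonal to $\check u_\ell$ and $\check w_\ell$.

By (G1), $B^k$ has row and column sums $\lesssim d^k$, so $\|B^k\|\lesssim d^k$. After decreasing $c_0$, we also have, for all $k\le c_0\log n$,
$$
\begin{gathered}
|\langle\mathbf 1,u_k\rangle-d|+|\langle\mathbf 1,w_k\rangle|+|\langle\check\chi,w_k\rangle-\lambda|+\big|\|w_k\|^2-dEW_k^2\big|\le Cn^{-1/10}\le Cd^{-2k},\\
\|u_{k+1}-u_k\|\le Cd^{-k/2},\qquad\|w_{k+1}-w_k\|\le C\kappa^{-k/2}.
\end{gathered}\tag{12}
$$
Indeed, each inner product or squared norm here is a vertex average of a local function. Truncate that function at $n^{1/20}$. By (G1) this changes nothing on the graph. It changes the tree expectation by $O(1/n)$, because $d^{-k}$ times the size of the depth-$k$ tree has bounded moments of every order. Now apply (G2), Markov's inequality and a union bound.

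The difference $(\Delta x^k,\Delta h^k)$ of two orbits of $F$, or of two orbits of $L$, satisfies entrywise
$$
|\Delta x^k|\le|\theta|^kB^k|\Delta x^0|+\sum_{i<k}|\Delta h^i|B^{k-1-i}\mathbf 1,\qquad|\Delta h^{k+1}|\le d\big(\langle\mathbf 1,|\Delta x^k|\rangle+|\Delta h^k|\big). \tag{13}
$$
Since $\|u_k\|\le C$, induction bounds $|\Delta h^k|$ by $C^{k+1}$ times the initial distance. Therefore, for all states and all $k\le c_0\log n$,
$$
\|F^kz-F^kz'\|\lesssim C^k\|z-z'\|. \tag{14}
$$
The same bound holds for $L$, and in the supremum norm.

### 4.2 The linearisation has one dominant direction

The next lemma shows that the field $h$ cancels the leading eigenvalue of $B$.

**Lemma 7.** For $\ell=\lfloor c\log n\rfloor$ with $0<c\le c_0/2$, in operator norm,
$$
\kappa^{-\ell}L^\ell=\Pi+\tilde O(\kappa^{-\ell/2}),\qquad\Pi(x,h):=\big(\lambda^{-1}\langle\check w_\ell,x\rangle w_\ell,\,0\big).
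$$

*Proof.* By the symmetry of $B$ and (12), the matrix of inner products of $(\check u_\ell,\check w_\ell)$ with $(u_\ell,w_\ell)$ is $\operatorname{diag}(d,\lambda)+O(n^{-1/10})$. Decompose $x$ into a combination of $u_\ell,w_\ell$ and a vector to which (G3) applies. Using (12) to replace $u_{2\ell},w_{2\ell}$ by $u_\ell,w_\ell$, we get
$$
B^\ell x=d^{\ell-1}\langle\check u_\ell,x\rangle u_\ell+\lambda^{\ell-1}\langle\check w_\ell,x\rangle w_\ell+\tilde O(d^{\ell/2}\|x\|). \tag{15}
$$

Let $\|(x,h)\|=1$ and $(x^j,h^j)=L^j(x,h)$. Put $e_j=\lambda^{-j-1}h^j$ and $p_j=\langle\check u_j,x\rangle/d$. The definition of $L$ and (12) give
$$
x^j=\theta^jB^jx-\lambda^j\sum_{i<j}e_iu_{j-1-i},\qquad\sum_{i\le j+1}e_i=p_j+O\Big(n^{-1/10}\sum_{i<j}|e_i|\Big).
$$
Since $|p_j-p_{j-1}|\le Cd^{-j/2}$, induction yields $|e_j|\le Cd^{-j/2}$ for $j\le\ell$. As $|\lambda|/\sqrt d=\sqrt\kappa$, this gives $|h^\ell|\le C\kappa^{\ell/2}$. It also gives
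$$\sum_{i<\ell}e_iu_{\ell-1-i}=p_\ell u_\ell+O(\ell d^{-\ell/2}).$$
In $x^\ell$, this sum cancels the contribution of the first term of (15). The second term contributes $\kappa^\ell\Pi(x,h)$. ∎

### 4.3 Linearisation without entrywise control

A state of small norm can have large entries. The next lemma shows that they do no harm.

**Lemma 8.** Fix $\eta>0$. For every sufficiently small $c>0$ and $\ell=\lfloor c\log n\rfloor$, simultaneously for all states with $\|z\|,\|z'\|\le n^{-\eta}$,
$$
\|F^\ell z-F^\ell z'-L^\ell(z-z')\|\lesssim\kappa^{\ell/2}\|z-z'\|.
$$
In particular, $\|F^\ell z-F^\ell z'\|\lesssim\kappa^\ell\|z-z'\|$ for such states.

*Proof.* Let $\Delta^k=F^kz-F^kz'$. Call a term *negligible* if its norm is at most $n^{Cc-\eta/2}\|\Delta^0\|$. For small $c$, such terms fit within the claimed bound.

Let $S$ be the set of vertices $v$ at which, in either orbit during the $\ell$ steps, $x_v$ or an incoming message exceeds $n^{-\eta/2}$ in modulus. Let $\Sigma$ be the set of directed edges whose tail is within distance $\ell$ of $S$. By (14), Chebyshev's inequality and (G1),
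$$|S|,|\Sigma|\le n^{1+Cc-\eta}.$$

Outside $S$, the relevant derivatives of $f$ and $\tanh$ are within $O(n^{-\eta})$ of their values at zero. The contribution of $S$ to the difference of the fields $h$ is negligible by Cauchy–Schwarz. Hence
$$
\Delta^{k+1}=L\Delta^k+(r^k,0)+\text{negligible},
$$
where $r^k$ is supported on edges with tail in $S$, and $\|r^k\|\le n^{Cc}\|\Delta^0\|$.

For $i<\ell$, the vector $B^ir^k$ is supported on $\Sigma$, so $\langle\mathbf 1,B^ir^k\rangle$ is negligible. By (14) for $L$, it follows that $L^i(r^k,0)=(\theta^iB^ir^k,0)+\text{negligible}$. Summing over $k$, we see that $\Delta^\ell-L^\ell\Delta^0$ is negligible outside the coordinates in $\Sigma$.

On $\Sigma$, bound $\Delta^\ell$ and $L^\ell\Delta^0$ separately by (13), and apply (15) to $|\Delta x^0|$. Each is then dominated entrywise by a sum of two vectors. The first has entries at most $n^{Cc}\|\Delta^0\|$, so its restriction to $\Sigma$ is negligible. The second has norm $\lesssim|\theta|^\ell d^{\ell/2}\|\Delta^0\|=\kappa^{\ell/2}\|\Delta^0\|$. ∎

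### 4.4 First stage: the random amplitude

Put $\gamma=\alpha-\frac12$ and $A_t=\kappa^{t-T_n}$. Fix $0<\eta\le\gamma/10$, small in terms of $d,\theta$. Then fix $c$ small in terms of $\eta$, and let $\ell=\lfloor c\log n\rfloor$. Let $t_*$ be the last multiple of $\ell$ with $A_{t_*}\le n^{-2\eta}$. Then $A_{t_*}\ge n^{-3\eta}$ and $t_*/\ell=O(1)$.

By (12), $\Pi$ is within $O(n^{-1/10})$ of a rank-one projection of bounded norm. Let $\Pi_*$ be the Riesz projection of $\kappa^{-\ell}L^\ell$ for the circle of radius $\frac12$ about $1$. By Lemma 7, it is real, has rank one, and equals $\Pi+\tilde O(\kappa^{-\ell/2})$. It commutes with $L^\ell$, and
$$\|L^\ell(1-\Pi_*)\|\lesssim\kappa^{\ell/2}.$$

Put $\xi=\Pi_*(w_\ell,0)$, and write $\Pi_*(x,0)=\langle\xi',x\rangle\xi$. Then $\xi=(w_\ell,0)+\tilde O(\kappa^{-\ell/2})$ and $\xi'=\lambda^{-1}\check w_\ell+o(1)$ in norm. Thus
$$\Pi_*z^0=A_0\zeta_n\xi,\qquad\zeta_n:=n^{-1/2}\sum_e\xi'_eg_e.$$
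By (12), $\|\xi'\|^2\to dEW^2/\lambda^2=1/(\kappa-1)$. Also $\max_e|\xi'_e|=o(\sqrt n)$, by (G1). Lindeberg's theorem, applied conditionally on the labelled graph, gives $\zeta_n\Rightarrow\mathcal N(0,1/(\kappa-1))$. We may assume $|\zeta_n|\le\log n$.

For $j\ell\le t_*$, let
$$b^j=L^{j\ell}(1-\Pi_*)z^0,\qquad y^j=z^{j\ell}-b^j.$$
Each coordinate of $b^j$ is a linear form in $g$ whose coefficient vector has Euclidean norm $\lesssim n^{-\alpha}\kappa^{j\ell/2}$. Sub-Gaussian tails give
$$\|b^j\|_\infty^2\lesssim n^{-\gamma}A_{j\ell}.$$

The functions $f$ and $\tanh$ have cubic Taylor remainders. By (14) in the supremum norm,
$$\|F^\ell b^j-L^\ell b^j\|\le n^{Cc}\|b^j\|_\infty^3\le A_{j\ell}.$$
Lemma 8, applied to $b^j+y^j$ and $b^j$, therefore gives
$$
y^{j+1}=L^\ell y^j+\tilde O(\kappa^{\ell/2}\|y^j\|+A_{j\ell}).
$$
By induction over the boundedly many blocks, $y^j=A_{j\ell}\big(\zeta_n\xi+\tilde O(\kappa^{-\ell/2})\big)$. The same induction keeps both states within the range of Lemma 8.

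Finally, $\|b^j\|\lesssim n^{-5\eta}\le n^{-2\eta}A_{t_*}$. With $\delta=(c\log\kappa)/4$, we conclude that
$$
z^{t_*}=A_{t_*}\big(\zeta_n(w_\ell,0)+O(n^{-\delta})\big). \tag{16}
$$

### 4.5 Second stage: the deterministic dynamics

For each $\zeta\in n^{-\delta}\mathbb Z$ with $|\zeta|\le2\log n$, run BP without the field:
$$
\bar x^0=A_{t_*}\zeta w_\ell,\qquad\bar x^{k+1}=Bf(\bar x^k),\qquad\bar x_v^{k+1}=\sum_{u\sim v}f(\bar x^k_{u\to v}).
$$
For $1\le k\le4\eta\log_\kappa n$, the value $\bar x_v^k$ is a function of a labelled ball of radius at most $c_0\log n$. On $\mathbb T$, the variable $\sigma_o\bar x_o^k$ has law $Q^k[A_{t_*}\zeta W_\ell]$. Also $E\tanh\bar x_o^k=0$, by symmetry under flipping all labels.

Fix a bounded Lipschitz $\varphi$. By (G2), Markov's inequality and a union bound over the $\tilde O(n^\delta)$ pairs $(\zeta,k)$,
$$
\frac1n\sum_v\tanh\bar x_v^k=O(n^{-1/10}),\qquad\frac1n\sum_v\varphi(\sigma_v\bar x_v^k)=\int\varphi\,dQ^k[A_{t_*}\zeta W_\ell]+O(n^{-1/10}). \tag{17}
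$$
The first estimate says that $F(\bar x^{k-1},0)=(\bar x^k,0)+O(n^{-1/10})$. Telescoping with (14) gives
$$
F^k(\bar x^0,0)=(\bar x^k,0)+O(n^{C\eta-1/10}). \tag{18}
$$

Now take $\zeta=\hat\zeta_n$, the grid point nearest to $\zeta_n$. By (16), the states $z^{t_*}$ and $(\bar x^0,0)$ have norm $\lesssim A_{t_*}$, and their distance is $\lesssim A_{t_*}n^{-\delta}$.

Apply Lemma 8 a second time, with an exponent $\eta'$ much smaller than $\delta$ and a correspondingly short block length $\ell'$. Each block multiplies both norms and the distance by at most $\tilde O(\kappa^{\ell'})$. After boundedly many blocks we reach a time $t$ with $n^{-3\eta'}\le A_t\le n^{-2\eta'}$. The distance is then $\lesssim n^{-\delta}$.

At most $4\eta'\log_\kappa n$ steps remain before any time $t_n=T_n+o(\log n)$. By (14), the distance during these steps is at most $n^{C\eta'-\delta}$, which is polynomially small.

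The vector of vertex values is an $\tilde O(1)$-Lipschitz function of the preceding state, in the normalised norms. Combining this comparison with (17) and (18), we obtain, for all integers $t_n=T_n+o(\log n)$,
$$
\frac1n\sum_v\varphi(\sigma_vx_v^{t_n})-\int\varphi\,dQ^{t_n-t_*}[A_{t_*}\hat\zeta_nW_\ell]\longrightarrow0\quad\text{in probability}. \tag{19}
$$
Inside the brackets, $\hat\zeta_n$ is treated as a constant.

## 5. Proofs of the theorems

**Theorem 1.** Apply Lemma 3 to (19), with $j=t_n-t_*$, $i=\ell$ and $s=\hat\zeta_n\kappa^{t_n-T_n}$. These values of $s$ are tight, and $\hat\zeta_n-\zeta_n\to0$. ∎

**Theorem 2.** Fix $\varepsilon>0$. The limit law of $\zeta_n$ has no atom at zero. By Proposition 4, we can choose a fixed integer $j$ and a compact interval $K\subset(0,\infty)$ with two properties:

* $H(s)$ is attracted for every $s\in K$;
* with $t'=\lfloor T_n\rfloor-j$, we have $|\hat\zeta_n|A_{t'}\in K$ with probability at least $1-\varepsilon$ for large $n$.

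By compactness, the iterates of $Q$ converge to $\mu^*$ uniformly on a neighbourhood of $H(K)$. On the event above, Lemma 3 places $Q^{t'-t_*}[A_{t_*}|\hat\zeta_n|W_\ell]$ in this neighbourhood for large $n$. Since $t_n-t'\to\infty$ and $Q$ commutes with reflection, (19) proves the first assertion.

The overlap needs one more argument, because $\mu^*$ has an atom at zero. Choose $u>0$ such that $\pm u$ are not atoms of $\mu^*$. Split $n^{-1}\sum_v\sigma_v\hat\sigma_v=S_1+S_2$, where $S_1$ collects the vertices with $|x_v^{t_n}|>u$. By the first assertion, $|S_1|\to\mathrm{OPT}-e(u)$ in probability, where $e(u)\to0$ as $u\downarrow0$.

Flipping $\hat\sigma_v$ on the other vertices gives another estimator, with overlap $|S_1-S_2|$. Applying (MNS) to both estimators, conditionally on the initial noise, gives $|S_1|+|S_2|\le\mathrm{OPT}+o(1)$ in probability. Hence $|S_2|\le e(u)+o(1)$. Letting $u\downarrow0$ shows that $|S_1+S_2|\to\mathrm{OPT}$. ∎

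## References

1. E. Abbe, E. Cornacchia, Y. Gu, Y. Polyanskiy. Stochastic block model entropy and broadcasting on trees with survey. arXiv:2101.12601.
2. E. Abbe, C. Sandon. Proof of the achievability conjectures for the general stochastic block model. *Comm. Pure Appl. Math.* 71 (2018).
3. J. Baker, P. Chigansky, K. Hamza, F. C. Klebaner. Persistence of small noise and random initial conditions. arXiv, 2018.
4. C. Bordenave, M. Lelarge, L. Massoulié. Non-backtracking spectrum of random graphs: community detection and non-regular Ramanujan graphs. *Ann. Probab.* 46 (2018). Numbering as in arXiv:1501.06087.
5. A. Coja-Oghlan, E. Mossel, D. Vilenchik. A spectral approach to analysing belief propagation for 3-colouring. *Combin. Probab. Comput.* 18 (2009).
6. A. Decelle, F. Krzakala, C. Moore, L. Zdeborová. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. *Phys. Rev. E* 84 (2011).
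7. S. B. Hopkins, Y. Hua, S. Mohanty, A. Rajaraman, D. Steurer. Optimal robust community detection. arXiv:2611.25157 (2026).
8. F. Krzakala, C. Moore, E. Mossel, J. Neeman, A. Sly, L. Zdeborová, P. Zhang. Spectral redemption: clustering sparse networks. arXiv:1306.5550.
9. G. Li, W. Fan, Y. Wei. Approximate message passing from random initialization with applications to $\mathbb Z_2$ synchronization. *PNAS* 120 (2023).
10. L. Massoulié. Community detection thresholds and the weak Ramanujan property. STOC 2014.
11. E. Mossel, J. Neeman, A. Sly. Reconstruction and estimation in the planted partition model. *Probab. Theory Related Fields* 162 (2015).
12. E. Mossel, J. Neeman, A. Sly. Belief propagation, robust reconstruction and optimal recovery of block models. *Ann. Appl. Probab.* 26 (2016).
13. E. Mossel, J. Neeman, A. Sly. A proof of the block model threshold conjecture. *Combinatorica* 38 (2018).
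14. T. Richardson, R. Urbanke. *Modern Coding Theory.* Cambridge University Press, 2008.
15. Q. Yu, Y. Polyanskiy. Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations. arXiv:2211.15242.
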